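\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=27mm,a4paper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\setlist[itemize,1]{label=\ensuremath{\diamond}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\re}{\mathrm e}
\newcommand{\ri}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dv}{div}

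\title[Asymptotic stability of periodic waves]{Asymptotic Stability of Periodic Waves in Klein-Gordon Systems against Localized Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove nonlinear asymptotic stability of planar, subluminal periodic waves in Klein-Gordon systems in all space dimensions $d\geq3$. The potential is any smooth function, the wave may have any amplitude, and the only stability assumption is diffusive spectral stability of the second variation of the energy. Small compactly supported perturbations decay at rate $t^{-(d-1)/2}$ up to logarithms, decay faster after a phase modulation, and scatter in the energy space. Neither integrability nor a reduction to a constant state is required. The result covers every spectrally stable periodic traveling wave of the sine-Gordon equation, the subluminal kink trains of every periodic scalar potential, and the tachyonic plane waves of the complex Klein-Gordon equation up to their stability boundary. The proof combines a Lorentz-invariant modulational ansatz, energy estimates on hyperboloids, and a dispersive estimate for matrix Hill operators that needs no genericity assumption.
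\end{abstract}

\maketitle

\section{Introduction}

We study the long-time dynamics near spatially periodic waves of the Klein-Gordon system
\begin{align}\label{e:KG}
u_{tt}-u_{xx}-\Delta_yu+V'(u)=0,\qquad t,x\in\RR,\quad y\in\RR^{n},\quad u(t,x,y)\in\RR^N,
\end{align}
in space dimension $d=n+1\geq3$. Here $V'$ is the gradient of a potential $V\in C^\infty(\RR^N,\RR)$. The system is Hamiltonian. It contains the sine-Gordon equation, where $N=1$ and $V(u)=1-\cos u$, and the complex Klein-Gordon equation, where $N=2$ and $V'(u)=f(|u|^2)u$.

A \emph{subluminal periodic wave} is a solution
\begin{align}\label{e:wave}
u(t,x,y)=\phi\Big(\frac{x-ct}{\sqrt{1-c^2}}\Big),\qquad c\in(-1,1),
\end{align}
whose profile is periodic, possibly up to a period of $V$. A Lorentz transformation reduces to $c=0$, and a rescaling normalizes the wavelength to $1$. We thus assume the following.
\begin{enumerate}[label=(H\arabic*)]
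\item The profile satisfies $\phi''=V'(\phi)$ and $\phi''\not\equiv0$. There is $\ell\in\RR^N$, possibly zero, with $\phi(\cdot+1)=\phi+\ell$ and $V(\cdot+\ell)=V$.
\end{enumerate}
The linearization of \eqref{e:KG} about $\phi$ is $\cL f=0$, where
\begin{align*}
\cL=\partial_t^2-\Delta_y+A,\qquad A=-\partial_x^2+Q(x),\qquad Q=V''(\phi).
\end{align*}
The matrix Hill operator $A$ is the second variation of the one-dimensional static energy at $\phi$. Let $A_\xi$ be its realization on $L^2(0,1)$ with boundary conditions $(f,f')(1)=\re^{\ri\xi}(f,f')(0)$. Translation invariance gives $A_0\phi'=0$, so $A$ cannot be positive definite. We assume that it is nonnegative and that its spectrum touches the origin in a nondegenerate way.
\begin{enumerate}[label=(H\arabic*),start=2]
\item There is $\theta>0$ such that $A_\xi\geq\theta\xi^2$ for all $\xi\in[-\pi,\pi]$.
\item The kernel of $A_0$ is spanned by $\phi'$.
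\end{enumerate}
These are the \emph{diffusive spectral stability} conditions, under which periodic waves in dissipative systems are known to be asymptotically stable \cite{Sch,JNRZ}.

Much less is known for Hamiltonian systems. The theory of Grillakis, Shatah, and Strauss \cite{GSS} applies to a periodic wave only if the perturbation is periodic as well. For localized perturbations on the line, orbital stability of plane waves was proved by Zhidkov \cite{Zh} for the nonlinear Schr\"odinger equation, and by Bukieda, Gar\'enaux, and de Rijk \cite{BGR} for the complex Klein-Gordon equation. In both cases a gauge symmetry turns the wave into a constant state. Bukieda and de Rijk \cite{BR} have since developed a method that applies to general periodic waves when a conserved energy has a diffusively spectrally stable second variation, and used it to prove modulational stability of cnoidal waves in the Korteweg-de Vries (KdV) equation. These results show that the perturbation stays small modulo a phase, which may grow in $L^2$. They do not yield decay.

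Decay near periodic waves is known at the \emph{linear} level for KdV-type equations \cite{Ro,ARS}, and long-time asymptotics are available for integrable equations by inverse scattering \cite{MT}. The authors of \cite{BGR} point to the lack of nonlinear asymptotic stability results for periodic waves in dispersive Hamiltonian systems. They ask whether one can be obtained in higher dimensions, and whether waves that do not reduce to constant states can be treated. We answer the two questions together: under (H1)--(H3) the wave is asymptotically stable in every dimension $d\geq3$.

\subsection{Goal, challenges, and strategy}

We want to deduce nonlinear decay from (H1)--(H3) alone, including in the physical dimension $d=3$. There are three obstacles. First, the equation for $u-\phi$ has quadratic terms without derivatives, while its lowest spectral band behaves like a wave equation and is expected to decay only like $t^{-1}$. Second, there are infinitely many bands, whose crossings, inflection points, and resonances are unknown. This precludes the explicit normal forms that are used near constant states with an acoustic mode \cite{GNT,GP}. Third, the coefficients depend on $x$ and do not decay.

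We address the first obstacle by writing
\begin{align}\label{e:ansatz}
u\big(t,x+\psi(t,x,y),y\big)=\phi(x)+w(t,x,y),\qquad w\cdot\phi'=0.
\end{align}
Such an ansatz is familiar from the dissipative theory \cite{DSSS,JNRZ}. We fix the phase $\psi$ by a pointwise orthogonality condition, which is possible because $A\geq0$ prevents $\phi'$ from vanishing. The resulting system is quasilinear, but it is local, variational, and Lorentz invariant in $(t,y)$. Its nonlinearity contains $\psi$ only through derivatives.

We then foliate spacetime by the surfaces $s=\sqrt{t^2-|y|^2}=\text{const}$ and commute with the symmetries in $(t,y)$ only. Energy estimates give decay at rate $s^{-n/2}$, which just fails to be integrable when $d=3$. The missing decay comes from the $x$-direction. Along each ray in the $(t,y)$-variables, the rescaled perturbation solves a one-dimensional equation $z_{ss}+Az=g$, in which the nonlinear part of $g$ has size $s^{-n/2}$ in $L^1(\RR)$. Hence \emph{any} algebraic $L^1$-$L^\infty$ decay of $\re^{\ri s\sqrt A}$ closes the argument, and resonances never have to be located. We prove that such decay always holds. The key points are that the band functions are algebraic over a field of functions of finite order, which limits their oscillation, and that they cannot be too close to straight lines.

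The closest precedent for this strategy is Cuccagna's proof of asymptotic stability of the planar $\phi^4$ kink in three dimensions \cite{Cu1}, which also pairs vector fields in the transverse variables with dispersion in the longitudinal one. For a single kink the translational mode is an isolated eigenvalue of $A$, whereas here it is the edge of a band. Hyperboloidal energies and the reduction along rays go back to Klainerman \cite{Kl}; see also \cite{Ho,LM}, and \cite{HS} for product spaces. The passage to a shifted Laplacian on hyperbolic space appears in \cite{Ta}. Decay for wave and Klein-Gordon equations with a \emph{scalar} periodic potential was studied in \cite{Ko,Cu2}.

\subsection{Main result}

Let $X$ be the completion of $C_c^\infty(\RR^d,\RR^N)^2$ in the linearized energy norm
\begin{align*}
\norm{(f,g)}_X^2=\int_{\RR^d}|g|^2+|f_x|^2+|\nabla_yf|^2+Qf\cdot f\dd x\dd y.
\end{align*}
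The equation $\cL f=0$ defines a unitary group on $X$.

\begin{theorem}\label{t:main}
Let $d\geq3$ and $R>0$, and assume {\upshape(H1)--(H3)}. There are constants $C,\varepsilon,\gamma>0$ with the following property. If $u_0,u_1\in C^\infty(\RR^d,\RR^N)$ are supported in the ball of radius $R$ about the origin and
\begin{align*}
E_0:=\norm{u_0}_{H^{3d+7}}+\norm{u_1}_{H^{3d+6}}\leq\varepsilon,
\end{align*}
then \eqref{e:KG} has a unique smooth solution on $[0,\infty)\times\RR^d$ with $(u,u_t)(0)=(\phi+u_0,u_1)$. For all $t\geq0$ it has the following properties.
\begin{itemize}
\item \emph{(Asymptotic stability)} We have
\begin{align}\label{e:main1}
\norm{u(t)-\phi}_{W^{1,\infty}}+\norm{u_t(t)}_{L^\infty}\leq CE_0\frac{\log^2(2+t)}{(1+t)^{\frac{d-1}2}}.
\end{align}
\item \emph{(Faster decay after modulation)} There are smooth $\psi$ and $w$ satisfying \eqref{e:ansatz} such that $\norm{\psi(t)}_{L^\infty}$ is bounded by the right-hand side of \eqref{e:main1}, and
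\begin{align}\label{e:main2}
\norm{w(t)}_{L^\infty}+\norm{w_x(t)}_{L^\infty}+\norm{\psi_x(t)}_{L^\infty}\leq\frac{CE_0}{(1+t)^{\frac{d-1}2+\gamma}}.
\end{align}
\item \emph{(Scattering)} There is a solution $u_+$ of $\cL u_+=0$ with initial data in $X$ such that
\begin{align}\label{e:main3}
\norm{(u-\phi,u_t)(t)-(u_+,\partial_tu_+)(t)}_X\leq CE_0(1+t)^{-\gamma}.
\end{align}
\end{itemize}
\end{theorem}

\begin{remark}\label{r:moving}
Theorem~\ref{t:main} also applies to the moving wave \eqref{e:wave}, perturbed at $t=0$ by smooth data that are supported in a fixed ball and small in $H^{3d+8}\times H^{3d+7}$. Indeed, the initial hyperplane $t=cx$ of the rest frame meets the domain of influence of the data in a compact set. Local well-posedness and the trace theorem provide admissible data on it. The two time variables are comparable for large times on the support of the perturbation, so the rate in \eqref{e:main1} holds in the original frame as well.
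\end{remark}

The hypotheses can be verified for large classes of waves.

\begin{corollary}\label{c:examples}
For $d\geq3$, the conclusions of Theorem~\ref{t:main} hold in the rest frame of each of the following waves.
\begin{enumerate}[label={\upshape(\roman*)}]
\item Every subluminal kink train, that is, every wave \eqref{e:wave} with $N=1$ and $\ell\neq0$, for every smooth nonconstant periodic potential $V$.
\item Every plane wave $a\re^{\ri kx+\ri\omega t}$, with $a>0$ and $\omega^2=k^2+f(a^2)$, of the complex Klein-Gordon equation with smooth $f$, provided that $f(a^2)<0$ and $a^2f'(a^2)>-2f(a^2)$.
\item The waves $\phi_\epsilon$, $|\epsilon|\ll1$, into which any wave satisfying {\upshape(H1)--(H3)} continues when $V$ is replaced by $V+\epsilon V_1$, where $V_1$ is smooth and $V_1(\cdot+\ell)=V_1$.
\end{enumerate}
\end{corollary}

\subsection{Discussion and outlook}

To our knowledge, Theorem~\ref{t:main} is the first nonlinear asymptotic stability result under localized perturbations for periodic waves of nonintegrable dispersive Hamiltonian equations that cannot be reduced to constant states.

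Its spectral hypotheses are close to necessary. If $A$ has negative spectrum, then $\cL f=0$ has exponentially growing solutions. Thus (H2)--(H3) add only nondegeneracy to spectral stability. For scalar waves satisfying (H1) they are equivalent to it; see \S\ref{s:spec}. For the sine-Gordon equation, Jones, Marangell, Miller, and Plaza \cite{JMMP} proved that the subluminal kink trains are the only spectrally stable periodic traveling waves. Hence \emph{every spectrally stable periodic traveling wave of the sine-Gordon equation is asymptotically stable in dimensions $d\geq3$}. The inequality in (ii) is exactly the sharp condition of \cite{BGR} in the tachyonic case $f(a^2)<0$. By (iii), these waves remain asymptotically stable when the gauge symmetry is slightly broken.

The exponent $(d-1)/2$ in \eqref{e:main1} is that of the free wave equation. We make no claim of optimality for the logarithm, the regularity index, or the small number $\gamma$. Our proof uses compact support of the perturbation and the existence of a rest frame. It therefore does not cover superluminal waves, such as plane waves with $f(a^2)>0$. The case $d=2$ remains open, and for $d=1$ the simulations in \cite{BGR} indicate that the phase does not decay.

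\subsection{Organization} We introduce the modulated variables in \S\ref{s:coord} and prove the dispersive estimate in \S\ref{s:disp}. Section~\ref{s:local} sets up the foliation and the local theory. Energy and decay estimates follow in \S\ref{s:energy} and \S\ref{s:decay}. Theorem~\ref{t:main} is proved in \S\ref{s:proof} and Corollary~\ref{c:examples} in \S\ref{s:spec}. Unless stated otherwise, (H1)--(H3) are in force. Constants denoted by $C$, or implicit in $\lesssim$ and $\approx$, may depend on $V,\phi,d,R$ and on the number of derivatives involved.

\section{Coordinate transformation and coercivity}\label{s:coord}

In this section we identify the quantities controlled by the linearized energy. We then show that, in the coordinates \eqref{e:ansatz}, the nonlinearity depends on these quantities only. We use the Bloch transform and its inverse,
\begin{align}\label{e:bloch}
\check f(\xi,x)=\sum_{l\in\ZZ}\re^{-\ri l\xi}f(x+l),\qquad f(x+l)=\frac1{2\pi}\int_{-\pi}^\pi\re^{\ri l\xi}\check f(\xi,x)\dd\xi,\qquad x\in[0,1].
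\end{align}
This transform is unitary up to a constant, commutes with periodic differential operators, and turns $A$ into the family $A_\xi$. In particular, (H2) implies $A\geq0$.

\begin{lemma}\label{l:basic}
If {\upshape(H1)} holds and $A\geq0$, then $\phi'$ has no zeros. If {\upshape(H1)--(H3)} hold, then $\overline Q=\int_0^1Q\dd x$ is positive definite.
\end{lemma}
\begin{proof}
Suppose $\phi'(x_0)=0$. Then $f=\phi'\mathbf 1_{[x_0,x_0+1]}$ is a nonzero element of $H^1(\RR)$. Integration by parts shows that the quadratic form of $A$ vanishes on $f$. Since $A\geq0$, we get $Af=0$. This is impossible for a nontrivial solution of a linear ODE that vanishes on an interval.

For a constant vector $e\neq0$ we have $\overline Qe\cdot e=\langle A_0e,e\rangle\geq0$. By (H3), equality would force $\phi'$ to be constant, which (H1) excludes.
\end{proof}

Every $\RR^N$-valued function $f$ of $x$ therefore has a unique decomposition $f=w-\psi\phi'$ with $\psi$ scalar and $w\cdot\phi'=0$. We set
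\begin{align*}
Tf=(\psi_x,w,w_x).
\end{align*}
This is a first-order differential operator with smooth periodic coefficients. There are smooth periodic matrices $P_1,\dots,P_6$ such that
\begin{align}\label{e:ids}
f_x=P_1f+P_2Tf,\qquad Af=P_3Tf+P_4\partial_xTf,\qquad\partial_xTf=P_5Tf+P_6Af.
\end{align}
The first identity is clear, and the second is $Af=-w_{xx}+Qw+\psi_{xx}\phi'+2\psi_x\phi''$. For the third, take the scalar product of this formula with $\phi'$ and use $w_{xx}\cdot\phi'=-2w_x\cdot\phi''-w\cdot\phi'''$ to solve for $\psi_{xx}$, and then for $w_{xx}$. Applying the fundamental theorem of calculus to $\psi$, we also find for $r\geq1$ that
\begin{align}
\norm f_{L^\infty}&\lesssim r^{-1/2}\norm f_{L^2}+r\norm{Tf}_{L^\infty},\label{e:interp}\\
\norm f_{L^\infty}&\lesssim r^{1/2}\norm{Tf}_{L^2}\qquad\text{if }\operatorname{supp}f\subset[-r,r].\label{e:poincare}
\end{align}
The next lemma is a version of the coercivity at the cost of a derivative that underlies \cite{BR}.

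\begin{lemma}\label{l:coercive}
For every integer $j\geq0$ and $f\in H^{j+1}(\RR)$ we have
\begin{align*}
\norm{Tf}_{H^j}\approx\norm{(1+A)^{j/2}A^{1/2}f}_{L^2}.
\end{align*}
\end{lemma}
\begin{proof}
Let $j=0$. Since $\norm{A^{1/2}(\psi\phi')}_{L^2}=\norm{\psi_x\phi'}_{L^2}$ and $\norm{A^{1/2}w}_{L^2}\lesssim\norm w_{H^1}$, the right-hand side is bounded by the left. It suffices to prove the converse on each Bloch fiber. Write $f=\re^{\ri\xi x}(a\phi'+g)$ with $a\in\mathbb C$ and $g$ periodic and orthogonal to $\phi'$ in $L^2(0,1)$. Put $b=\norm{A_\xi^{1/2}f}$. By (H2) we have $|\xi|(|a|+\norm g_{L^2})\lesssim b$. Since $\norm{A_\xi^{1/2}(\re^{\ri\xi x}\phi')}=|\xi|\norm{\phi'}$, it follows that $\norm{A_\xi^{1/2}(\re^{\ri\xi x}g)}\lesssim b$. By (H3),
\begin{align*}
\norm g_{H^1}^2\lesssim\norm{A_0^{1/2}g}^2\leq\norm{A_\xi^{1/2}(\re^{\ri\xi x}g)}^2+2|\xi|\norm g_{L^2}\norm{g'}_{L^2}\lesssim b^2+b\norm g_{H^1}.
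\end{align*}
Thus $\norm{Tf}_{L^2(0,1)}\lesssim|\xi||a|+\norm g_{H^1}\lesssim b$.

For $j\geq1$ both sides are comparable to $\norm{Tf}_{L^2}+\norm{Af}_{H^{j-1}}$. For the left-hand side this follows from \eqref{e:ids}. For the right-hand side it follows from the case $j=0$, the spectral theorem, and elliptic regularity.
\end{proof}

We turn to the nonlinear change of variables. For fixed $(t,y)$, let $[f]_j$ denote the supremum over $x\in\RR$ of all derivatives of $f$ in $(t,x,y)$ of order at most $j$.

\begin{lemma}\label{l:coord}
There is $r_0>0$ with the following property. Let $u$ be smooth and satisfy
\begin{align}\label{e:tube}
|u-\phi|+|u_x-\phi'|\leq r_0
\end{align}
for all $x\in\RR$ and all $(t,y)$ in some region. Then \eqref{e:ansatz} has a unique small solution $(\psi,w)$. It is smooth and satisfies $|\psi_x|\leq\frac12$. The function
\begin{align*}
v=w-\psi\phi'
\end{align*}
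vanishes wherever $u=\phi$, and $[v]_j\lesssim[u-\phi]_j$ if $[u-\phi]_j\leq1$. Conversely, we have
\begin{align}\label{e:back}
\norm{u-\phi}_{W^{1,\infty}_x}\lesssim\norm v_{W^{1,\infty}_x},\qquad\text{and}\qquad[u-\phi-v]_1\lesssim[v]_2^2\quad\text{if }[v]_2\leq1.
\end{align}
\end{lemma}
\begin{proof}
We suppress $(t,y)$. By Lemma~\ref{l:basic}, for small $r_0$ the function $r\mapsto(u(x+r)-\phi(x))\cdot\phi'(x)$ has derivative bounded below by a positive constant on a fixed interval about $0$. Its value at $0$ is $\cO(|u(x)-\phi(x)|)$. It therefore has a unique zero $\psi(x)$ in this interval, and $|\psi(x)|\lesssim|u(x)-\phi(x)|$. Smoothness and the bounds on $\psi_x$ and $v$ follow by implicit differentiation. Finally, we have
\begin{align*}
(u-\phi-v)(x+\psi)=\big(v(x)-v(x+\psi)\big)-\big(\phi(x+\psi)-\phi(x)-\psi\phi'(x)\big).
\end{align*}
Since $x\mapsto x+\psi$ is a diffeomorphism with derivative at least $\frac12$, Taylor's theorem gives \eqref{e:back}.
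\end{proof}

We write $\partial f$ for the differential of $f$ in the variables $(t,y)\in\RR^{1+n}$. We identify one-forms with vector fields through the Minkowski metric $\eta=\operatorname{diag}(-1,1,\dots,1)$. Set
\begin{align*}
\cD f=(\partial f,Tf),\qquad\cD^*(Y,g)=-\dv Y+T^*g,
\end{align*}
where $\dv$ is the divergence in $(t,y)$. Thus $\cD^*$ is the formal adjoint of $\cD$.

\begin{proposition}\label{p:equation}
If $u$ solves \eqref{e:KG} and satisfies \eqref{e:tube}, then
\begin{align}\label{e:v}
\cL v=F,\qquad F=-\cD^*\big(\cC'(x,\cD v)\big).
\end{align}
Here $\cC(x,\cdot)$ is a smooth real function that vanishes to third order at $0$, and primes denote derivatives in its second argument. It is smooth and periodic in $x$, and depends on $\partial v$ only through the contractions $\eta^{\mu\nu}\partial_\mu v_i\partial_\nu v_j$.
\end{proposition}
\begin{proof}
Equation \eqref{e:KG} is the Euler-Lagrange equation of the density $\frac12\eta^{\mu\nu}\partial_\mu u\cdot\partial_\nu u+\frac12|u_x|^2+V(u)$. Differentiating \eqref{e:ansatz}, we find at the point $(t,x+\psi,y)$ that
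\begin{align*}
u_x=p:=\frac{\phi'+w_x}{1+\psi_x},\qquad\partial_\mu u=K\partial_\mu v,\qquad K:=I+\frac{(p-\phi')(\phi')^\top}{|\phi'|^2}.
\end{align*}
After the substitution $x\mapsto x+\psi$, the density becomes
\begin{align}\label{e:lagr}
\tfrac12(1+\psi_x)\,\eta^{\mu\nu}K\partial_\mu v\cdot K\partial_\nu v+W(x,Tv),\qquad W=(1+\psi_x)\big(\tfrac12|p|^2+V(\phi+w)\big).
\end{align}
This is a function of $(x,\cD v)$ that is periodic in $x$ by (H1). A compactly supported variation of $v$ induces a compactly supported variation of $u$. Hence $v$ solves the Euler-Lagrange equation of \eqref{e:lagr}.

Let $\cC$ be \eqref{e:lagr} minus its Taylor polynomial of degree two in $\cD v$. It remains to check that this polynomial contributes $\cL v$. The first term of \eqref{e:lagr} contributes $v_{tt}-\Delta_yv$. For the second, take $v=\epsilon f$ with $f\in C_c^\infty(\RR)$. Then $u=\phi+\epsilon f+\cO(\epsilon^2)$ with compactly supported remainder. Since $\phi$ is a critical point of the static energy,
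\begin{align*}
\int_\RR W(x,\epsilon Tf)-W(x,0)\dd x=\tfrac12\epsilon^2\langle Af,f\rangle+\cO(\epsilon^3).
\end{align*}
So the linear part of $W$ contributes nothing and its quadratic part contributes $Av$.
\end{proof}

\section{Dispersive estimate}\label{s:disp}

This section establishes the one-dimensional decay estimate. The proof uses only that $Q$ is smooth, symmetric, and periodic, that $A\geq0$, and that $\overline Q$ is invertible. We write $\norm g_{BV}$ for the supremum of $|g|$ plus its total variation.

\begin{proposition}\label{p:disp}
There is $\kappa\in(0,1)$ such that, for all $\tau\in\RR$ and all $g$ of bounded variation on $[0,\infty)$,
\begin{align*}
\big\lVert\re^{\ri\tau\sqrt A}g(\sqrt A)(1+A)^{-2}\big\rVert_{L^1(\RR)\to L^\infty(\RR)}\lesssim\norm g_{BV}(1+|\tau|)^{-\kappa}.
\end{align*}
\end{proposition}

The operators $\re^{-\ri\xi x}A_\xi\re^{\ri\xi x}$ form a self-adjoint holomorphic family of type (A) with compact resolvent. By Rellich's theorem \cite[Theorem~VII.3.9]{Ka}, there is an orthonormal basis of eigenfunctions $\varphi_j(\xi,\cdot)$ of $A_\xi$, with eigenvalues $\lambda_j(\xi)$, $j\geq1$, all real analytic in $\xi\in\RR$. We put $\mu_j=\sqrt{\lambda_j}$. The quadratic form of $A_{\xi+\sigma}$ at $\re^{\ri\sigma x}\varphi_j(\xi,\cdot)$ equals $\lambda_j+\sigma\lambda_j'+\sigma^2$ and is nonnegative for all real $\sigma$. Therefore
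\begin{align}\label{e:speed}
|\mu_j'|\leq1\qquad\text{wherever }\mu_j>0.
\end{align}
We label the branches so that $\lambda_j(0)$ is nondecreasing. The min-max principle and \eqref{e:speed} give $1+\mu_j\approx j$ on $[0,2\pi]$, and hence $\norm{\varphi_j}_{L^\infty}^2\lesssim\norm{\varphi_j}_{H^1}\lesssim j$.

Let $Y(x,\lambda)$ be the fundamental matrix of $f''=(Q-\lambda)f$, written as a system for $(f,f')$, with $Y(0,\lambda)=I$. Set
\begin{align*}
M(\lambda)=Y(1,\lambda),\qquad\cE(\lambda,\rho)=\det(M(\lambda)-\rho).
\end{align*}
The matrix $Y$ is entire in $\lambda$, and Gr\"onwall's inequality gives
\begin{align}\label{e:Y}
|Y(x,z^2)|\lesssim(1+|z|)\re^{|\operatorname{Im}z|},\qquad x\in[0,1],\ z\in\mathbb C.
\end{align}
The eigenvalues of $A_\xi$ are the zeros of $\cE(\cdot,\re^{\ri\xi})$. As $\cE$ is monic of degree $2N$ in $\rho$, each $\lambda_j$ takes any given value at most $2N$ times on $[0,2\pi)$.

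Let $\mathcal J$ contain one index from each class of identical branches. For $j\in\mathcal J$ we define
\begin{align*}
\Pi_j(\xi;x,x')=\sum_{i:\,\lambda_i\equiv\lambda_j}\varphi_i(\xi,x)\varphi_i(\xi,x')^*.
\end{align*}
The sum has at most $2N$ terms. For all but finitely many $\xi\in[0,2\pi]$ it is the kernel of the full eigenprojection of $A_\xi$ at $\lambda_j(\xi)$.

\subsection{Oscillation of the bands}

Nearly crossing bands may have very large derivatives. The following lemma bounds their oscillation nonetheless.

\begin{lemma}\label{l:count}
For $j\in\mathcal J$, the interval $[0,2\pi]$ splits into at most $Cj^C$ intervals, in the interior of each of which $\mu_j$ is positive and both $\mu_j$ and $\mu_j'$ are monotone. Moreover, $\norm{\Pi_j(\cdot;x,x')}_{BV[0,2\pi]}\leq Cj^C$ for all $x,x'\in[0,1]$.
\end{lemma}
\begin{proof}
Let $\mathscr O$ be the ring of entire functions of $\lambda$ of finite order, and let $\mathscr R=\mathscr O[\rho,\rho^{-1}]$. For $p\in\mathscr R$ we write $p_j(\xi)=p(\lambda_j(\xi),\re^{\ri\xi})$.

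\emph{Step 1: for fixed $p\in\mathscr R$, each $p_j$ vanishes identically or has at most $Cj^C$ zeros in $[0,2\pi]$.} We may assume $p\in\mathscr O[\rho]$. For some nonzero $b\in\mathscr O$ we can factor $b\cE=\cE^1\cdots\cE^r$, where the $\cE^i\in\mathscr O[\rho]$ are irreducible over the quotient field of $\mathscr O$. For each $i$ there are $b^i\in\mathscr O\setminus\{0\}$ and $q,\tilde q\in\mathscr O[\rho]$ such that
\begin{align*}
\text{either}\quad b^ip=q\cE^i\qquad\text{or}\quad qp+\tilde q\cE^i=b^i.
\end{align*}
Given $j$, analyticity provides an $i$ with $\cE^i_j\equiv0$. In the first case $p_j\equiv0$, because $\lambda_j$ is nonconstant. In the second case, $\lambda_j$ maps every zero of $p_j$ in $[0,2\pi]$ to a zero of $b^i$ in the disk $|\lambda|\leq Cj^2$. By Jensen's formula this disk contains at most $Cj^C$ zeros, and each has at most $2N+1$ preimages.

\emph{Step 2: tame sequences.} Call a sequence $(a_j)_{j\in\mathcal J}$ of real-analytic functions \emph{tame} if there is a finite subset of $\mathscr R$ that contains, for each $j$, elements $p,q$ with $q_ja_j=p_j$ and $q_j\not\equiv0$. Tame sequences are closed under sums, products, and complex conjugation. By Step 1, the $j$th member of a tame sequence vanishes identically or has at most $Cj^C$ zeros in $[0,2\pi]$.

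Let $Y_1$ consist of the first $N$ rows of $Y$, and let $\Phi_i$ be the column vector $(\varphi_i,\partial_x\varphi_i)(\xi,0)$. Then
\begin{align}\label{e:Pi}
\Pi_j(\xi;x,x')=Y_1(x,\lambda_j)\,G_j(\xi)\,Y_1(x',\lambda_j)^\top,\qquad G_j=\sum_{i:\,\lambda_i\equiv\lambda_j}\Phi_i\Phi_i^*,
\end{align}
where $G_j$ is real analytic and $|G_j|\leq Cj^C$. We claim that $(\lambda_j')$ and the entries of $(G_j)$ are tame.

Put $\rho=\re^{\ri\xi}$ and $J=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. By variation of constants and the Wronskian identity $Y^\top JY=J$, the kernel of $(A_\xi-\lambda)^{-1}$ is
\begin{align*}
Y_1(x,\lambda)\big(\rho(M(\lambda)-\rho)^{-1}+\mathbf 1_{x<x'}\big)J^{-1}Y_1(x',\lambda)^\top.
\end{align*}
The map sending a matrix $G$ to the kernel $Y_1(x,\lambda)GY_1(x',\lambda)^\top$ is injective, as one sees from the Cauchy data at $x=x'=0$. Since the resolvent has simple poles, so does $(M(\cdot)-\rho)^{-1}$. Consequently, the zeros of $\cE(\cdot,\rho)$ have order at most $2N$, and for all but finitely many $\xi\in[0,2\pi]$,
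\begin{align*}
G_j=\lim_{\lambda\to\lambda_j}(\lambda_j-\lambda)\rho(M(\lambda)-\rho)^{-1}J^{-1}.
\end{align*}
Let $r\in\{1,\dots,2N\}$ be minimal with $(\partial_\lambda^r\cE)_j\not\equiv0$. Differentiating $(\partial_\lambda^{r-1}\cE)_j\equiv0$, and using Cramer's rule in the limit above, we obtain
\begin{align*}
(\partial_\lambda^r\cE)_j\,\lambda_j'=-(\ri\rho\,\partial_\rho\partial_\lambda^{r-1}\cE)_j,\qquad(\partial_\lambda^r\cE)_j\,G_j=-r\big(\rho\,\partial_\lambda^{r-1}\operatorname{adj}(M-\rho)\big)_jJ^{-1}.
\end{align*}
The entries of $M$ lie in $\mathscr O$ by \eqref{e:Y}, so the claim follows.

\emph{Step 3: conclusion.} Since $(\lambda_j')$ is tame, the chain and quotient rules show that derivatives of tame sequences are tame. Cutting $[0,2\pi]$ at the isolated zeros of $\lambda_j$, of $\lambda_j'$, and of $2\lambda_j\lambda_j''-(\lambda_j')^2=4\mu_j^3\mu_j''$ proves the first assertion. In the same way, the real and imaginary parts of each entry of $G_j$ have at most $Cj^C$ intervals of monotonicity. Hence $\norm{G_j}_{BV}\leq Cj^C$. The second assertion follows from \eqref{e:Pi}, \eqref{e:speed}, \eqref{e:Y}, and Cauchy's estimate.
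\end{proof}

\subsection{Curvature of the bands}

Next we show that no band is nearly straight on a long interval.

\begin{lemma}\label{l:curved}
There is $p\in\mathbb N$ with the following property. Let $j\geq1$, $c\in\RR$, and $\epsilon\in(0,1)$. If $\mu_j>0$ and $|\mu_j'-c|\leq\epsilon$ on an open interval $I\subset[0,2\pi]$, then $|I|\leq Cj^C\epsilon^{1/(p+1)}$.
\end{lemma}
\begin{proof}
By \eqref{e:speed} we may assume $|c|\leq2$. For $z_0\geq0$ and $\xi_0\in\RR$ consider the entire function
\begin{align*}
\Psi(\sigma)=\det\Big(\re^{-\ri(\xi_0+\sigma)}M\big((z_0+c\sigma)^2\big)-1\Big).
\end{align*}
We first prove that, for some $p$ and uniformly in $z_0,\xi_0,c$,
\begin{align}\label{e:jet}
\max_{0\leq i\leq p}|\Psi^{(i)}(0)|\gtrsim(1+z_0)^{-22N}.
\end{align}

\emph{Step 1: block diagonalization at high frequency.} Fix $k=22N+1$. Define periodic matrices by $S_1=Q/2$ and $2S_{i+1}=-S_i'-\sum_{a=1}^{i-1}S_aS_{i-a}$. Then
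\begin{align*}
S_\pm=\pm\ri z+\sum_{i=1}^k(\pm\ri z)^{-i}S_i\qquad\text{satisfies}\qquad S_\pm'+S_\pm^2=Q-z^2+\cO(|z|^{-k}).
\end{align*}
For large $|z|$, the periodic substitution $f=a_++a_-$, $f'=S_+a_++S_-a_-$ is invertible. It turns $f''=(Q-z^2)f$ into $a_\pm'=S_\pm a_\pm+\cO(|z|^{-k})(a_+,a_-)$. Hence, for $|\operatorname{Im}z|\leq2$ and large $\operatorname{Re}z$, the matrix $M(z^2)$ is similar to
\begin{align*}
\operatorname{diag}\big(\re^{\ri z}B_+,\re^{-\ri z}B_-\big)+\cO(|z|^{-k}),\qquad B_\pm=1\pm\frac{\overline Q}{2\ri z}+\cO(|z|^{-2}),
\end{align*}
where $B_\pm$ is the monodromy matrix of $a'=(S_\pm\mp\ri z)a$ and is entire in $1/z$.

The eigenvalues of $z(B_\pm-1)$ are convergent Puiseux series in $1/z$. So the eigenvalues of $\re^{\pm\ri z}B_\pm$ can be written as $\re^{\pm\ri\zeta(z)}$, where each of the $2N$ functions $\zeta$ is holomorphic in a right half-plane and satisfies
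\begin{align*}
\zeta(z)=z-\frac q{2z}+o(|z|^{-1})
\end{align*}
for some eigenvalue $q$ of $\overline Q$. By Lemma~\ref{l:basic} we have $q\neq0$. Cauchy's estimate on disks of radius $z/2$ gives $\zeta'(z)\to1$ and $|\zeta''(z)|\approx z^{-3}$ for real $z\to\infty$.

\emph{Step 2: proof of \eqref{e:jet} for large $z_0$.} For complex $|\sigma|\leq1$, Step 1 yields
\begin{align*}
\Psi(\sigma)=\prod_{\nu=1}^{2N}b_\nu(\sigma)+\cO(z_0^{-k}),\qquad b_\nu=\re^{\ri\beta_\nu}-1,\qquad\beta_\nu(\sigma)=\pm\zeta_\nu(z_0+c\sigma)-\xi_0-\sigma.
\end{align*}
The $b_\nu$ are holomorphic and uniformly bounded. If $|c|\leq\frac12$, then $|\beta_\nu'(0)|\geq\frac14$. Otherwise $|\beta_\nu''(0)|\gtrsim z_0^{-3}$. In both cases $|b_\nu'(0)|+|b_\nu''(0)|\gtrsim z_0^{-3}$.

Let $\norm\cdot$ be the supremum norm on the disk $|\sigma|\leq z_0^{-4}$, and let $\pi_\nu$ be the quadratic Taylor polynomial of $b_\nu$. Then $\norm{\pi_\nu}\gtrsim z_0^{-11}$ and $\norm{b_\nu-\pi_\nu}\lesssim z_0^{-12}$. By compactness and scaling, polynomials of bounded degree satisfy $\norm{\prod\pi_\nu}\approx\prod\norm{\pi_\nu}$. Therefore $\pi=\prod\pi_\nu$ obeys
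\begin{align*}
\norm\pi\gtrsim z_0^{-22N},\qquad\norm{\Psi-\pi}\lesssim z_0^{-1}\norm\pi.
\end{align*}
By Cauchy's estimate, the Taylor polynomial of $\Psi$ of degree $4N$ has norm at least $\frac12\norm\pi$ once $z_0\geq z_*$, for some fixed $z_*$. This gives \eqref{e:jet} with $p=4N$.

\emph{Step 3: proof of \eqref{e:jet} for $z_0\leq z_*$.} The function $\Psi$ never vanishes identically. For $c=0$ this holds because $\cE(z_0^2,\cdot)$ is a monic polynomial. For $c\neq0$ it follows from Step 2, applied at a real $\sigma$ with $z_0+c\sigma\geq z_*$. Thus some derivative of $\Psi$ at $0$ is nonzero, and it remains so for nearby parameters. Compactness of $[0,z_*]\times(\RR/2\pi\ZZ)\times[-2,2]$ gives \eqref{e:jet} after increasing $p$.

\emph{Step 4: conclusion.} Put $r=\epsilon^{1/(p+1)}$. We may assume $|I|\geq r$. Let $\xi_0$ be the left endpoint of $I$ and let $z_0=\mu_j(\xi_0)$. For $\sigma\in[0,r]$ we have $|\mu_j(\xi_0+\sigma)-z_0-c\sigma|\leq\epsilon$. Since $\cE(\mu_j^2,\re^{\ri\xi})=0$, estimate \eqref{e:Y} and Cauchy's estimate give
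\begin{align*}
|\Psi|\leq Cj^Cr^{p+1},\qquad|\Psi^{(p+1)}|\leq Cj^C\qquad\text{on }[0,r].
\end{align*}
The Taylor polynomial of $\Psi$ of degree $p$ is thus bounded by $Cj^Cr^{p+1}$ on $[0,r]$. It follows that $|\Psi^{(i)}(0)|\leq Cj^Cr$ for $i\leq p$. Comparing with \eqref{e:jet}, we find $1\leq Cj^Cr$. This proves the lemma because $|I|\leq2\pi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:disp}]
Normalize $\norm g_{BV}=1$. For $x,x'\in[0,1]$ and $l\in\ZZ$, the kernel of the operator at $(x+l,x')$ is $\frac1{2\pi}\sum_{j\in\mathcal J}I_j$, where
\begin{align*}
I_j=\int_0^{2\pi}\re^{\ri(\tau\mu_j+l\xi)}\frac{g(\mu_j)}{(1+\lambda_j)^2}\,\Pi_j(\xi;x,x')\dd\xi.
\end{align*}
We have $|I_j|\lesssim j^{-3}$, which settles the case $|\tau|\leq1$.

Let $|\tau|>1$, $c=-l/\tau$, and $\epsilon=|\tau|^{-(p+1)/(p+2)}$. In each interval from Lemma~\ref{l:count}, the set $\{|\mu_j'-c|\leq\epsilon\}$ is a subinterval, whose length is bounded by Lemma~\ref{l:curved}. On the at most two remaining subintervals, the phase has a monotone derivative of modulus at least $|\tau|\epsilon$. By van der Corput's lemma, the integral of $\re^{\ri(\tau\mu_j+l\xi)}$ over any subinterval of $[0,2\pi]$ is therefore bounded by
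\begin{align*}
Cj^C\big(\epsilon^{1/(p+1)}+(|\tau|\epsilon)^{-1}\big)\leq Cj^C|\tau|^{-1/(p+2)}.
\end{align*}
By Lemma~\ref{l:count}, the amplitude in $I_j$ has $BV$-norm at most $Cj^C$. Integration by parts gives $|I_j|\leq Cj^C|\tau|^{-1/(p+2)}$. A weighted geometric mean of the two bounds on $I_j$ yields $|I_j|\lesssim j^{-2}|\tau|^{-\kappa}$ for some $\kappa\in(0,1)$, and we sum over $j$.
\end{proof}

\section{Hyperbolic coordinates and local existence}\label{s:local}

We now introduce the foliation on which the nonlinear argument takes place, and solve \eqref{e:KG} up to its first leaf. For the rest of the proof we fix
\begin{align}\label{e:constants}
m=n+4,\qquad\delta=\frac\kappa{45(m+7)},\qquad s_0=R+2.
\end{align}

For $t>|y|$ we write $(t,y)=s\omega$, where $s=\sqrt{t^2-|y|^2}$ and $\omega$ lies in the unit hyperboloid $\HH^n$. We equip $\HH^n$ with its hyperbolic metric $g_\HH$, measure $\mathrm d\omega$, gradient $\nabla_\omega$, and Laplacian $\Delta_\omega$. Let $\Sigma_s\simeq\HH^n\times\RR_x$ be the level set of $s$, and let $\varpi=t/s\geq1$, a function of $\omega$ alone. Then
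\begin{align*}
\mathrm dt\dd y=\varpi^{-1}\dd s\dd y=s^n\dd s\dd\omega.
\end{align*}
We have $\partial_t^2-\Delta_y=\partial_s^2+ns^{-1}\partial_s-s^{-2}\Delta_\omega$. So $z=s^{n/2}f$ satisfies
\begin{align}\label{e:conj}
s^{n/2}\cL f=z_{ss}+s^{-2}Bz+Az,\qquad B=-\Delta_\omega-\tfrac14n(n-2).
\end{align}
McKean's inequality \cite{McK} states that $-\Delta_\omega\geq\frac14(n-1)^2$ on $L^2(\HH^n)$. Since $(n-1)^2=n(n-2)+1$, it gives
\begin{align}\label{e:gap}
\langle Bz,z\rangle_{L^2(\HH^n)}\approx\norm{\nabla_\omega z}_{L^2(\HH^n)}^2+\norm z_{L^2(\HH^n)}^2.
\end{align}

Let $\Gamma$ denote any of the vector fields
\begin{align*}
\partial_t,\qquad\partial_{y_a},\qquad L_a=t\partial_{y_a}+y_a\partial_t,\qquad\Omega_{ab}=y_a\partial_{y_b}-y_b\partial_{y_a},
\end{align*}
and let $\Gamma^\alpha$ denote a product of $|\alpha|$ of them. They act on tensors on $\RR^{1+n}$ by Lie differentiation, and so commute with $\cL$, $\cD$, $\cD^*$, and $\partial_x$. On functions we have $\Delta_\omega=\sum_aL_a^2-\sum_{a<b}\Omega_{ab}^2$.

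We always measure tensors on $\RR^{1+n}$ in the Riemannian metric $\mathrm ds^2+s^2g_\HH$. For instance,
\begin{align*}
|\cD f|^2=|f_s|^2+s^{-2}|\nabla_\omega f|^2+|Tf|^2.
\end{align*}
As $\eta=-\mathrm ds^2+s^2g_\HH$, contractions with $\eta$ are bounded in this norm, uniformly up to the light cone. This is how Lorentz invariance will enter the nonlinear estimates. We abbreviate
\begin{align*}
|g|_j=\sum_{i+|\alpha|\leq j}|\partial_x^i\Gamma^\alpha g|.
\end{align*}

\begin{lemma}\label{l:geometry}
Let $s\geq1$, and let $\nabla$ be the flat connection of $\RR^{1+n}$. Functions $g$ and vector fields $Y$ satisfy
\begin{align}\label{e:frame}
|\partial g|\lesssim\sum_\Gamma|\Gamma g|,\qquad|\dv Y|+|\nabla Y|\lesssim|Y|+\sum_\Gamma|\Gamma Y|.
\end{align}
Moreover, let $g$ be a function or one-form with values in a Hilbert space. Then, at each point of the hyperboloid $t^2-|y|^2=s^2$ and with integrals taken over this hyperboloid,
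\begin{align}\label{e:sobolev}
t^n\norm g^2\lesssim\sum_{|\alpha|\leq n}\int\norm{\Gamma^\alpha g}^2\dd y,\qquad\varpi^{n-1}\norm g^2\lesssim\sum_{|\alpha|\leq n}\int\norm{\Gamma^\alpha g}^2\dd\omega.
\end{align}
\end{lemma}
\begin{proof}
By rotation invariance it suffices to prove \eqref{e:frame} at a point with $y=(r,0,\dots,0)$. There an orthonormal frame is given by
\begin{align*}
e_1=s^{-1}L_1,\qquad e_0=\partial_s=\tfrac st\partial_t+\tfrac rte_1,\qquad e_a=\partial_{y_a}\quad(a\geq2).
\end{align*}
Thus each $e_i$ is a combination of translations and $L_1$ with coefficients bounded by $1$, which proves the first bound. For the second we use $\nabla_\Gamma Y=[\Gamma,Y]+\nabla_Y\Gamma$. The last term vanishes for translations. The map $Y\mapsto\nabla_YL_1$ exchanges $e_0$ and $e_1$ and annihilates the other frame vectors, so it has norm $1$.

For \eqref{e:sobolev}, parametrize the hyperboloid by $y$, so that $L_a=t\partial_{y_a}$. Given a point $(t_*,y_*)$ on it, we have $t\approx t_*$ on the ball $|y-y_*|\leq t_*/2$. Rescale this ball to unit size and apply the embedding $W^{n,1}\hookrightarrow L^\infty$ to $\norm g^2$. The $L_a$ preserve the metric $\mathrm ds^2+s^2g_\HH$, so the Leibniz rule gives the first inequality, with the integral taken over the ball. The second follows because $\mathrm dy=s^n\varpi\dd\omega$.
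\end{proof}

We translate time so that the data of Theorem~\ref{t:main} are posed at $t=s_0$. By finite speed of propagation, $u-\phi$ is supported in
\begin{align*}
\cK=\big\{t\geq s_0,\ x^2+|y|^2\leq(t-1)^2\big\},
\end{align*}
and by Lemma~\ref{l:coord} so is $v$. On $\cK$ we have $s^2\geq x^2+2t-1$, and hence
\begin{align}\label{e:support}
|x|\leq s,\qquad s\leq t\leq s^2.
\end{align}
In particular, $\cK\cap\{s\leq s_1\}$ is compact for each $s_1$.

The difference $u-\phi$ solves a semilinear wave equation whose nonlinearity is smooth, periodic in $x$, and zero at $u=\phi$. We use two standard facts about such equations; see \cite[\S6.4]{Ho} and \cite{LM}. First, on a fixed time interval, small data give a unique smooth solution whose Sobolev norm is bounded by a multiple of that of the data. As $3d+7>2m+1+d/2$, for small $E_0$ the solution exists for $s_0\leq t\leq(s_0+1)^2$, and
\begin{align}\label{e:initial}
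[u-\phi]_{2m+1}+[v]_{2m+1}\lesssim E_0\qquad\text{for }s_0\leq t\leq(s_0+1)^2.
\end{align}
This region contains $\cK\cap\{s\leq s_0+1\}$. Second, if a smooth solution is defined for $s<s_1$ and $u-\phi$ is bounded together with its first derivatives, then it extends smoothly beyond the spacelike surface $\Sigma_{s_1}$.

\section{Energy estimates}\label{s:energy}

In this section and the next, $v$ is a smooth solution of \eqref{e:v} for $s_0\leq s\leq s_1$. We assume that it is supported in $\cK$, satisfies \eqref{e:initial} with $E_0\leq1$, and obeys
\begin{align}\label{e:boot}
\varpi^{1/2}|\cD v|_m\leq\varepsilon_1s^{-n/2-\delta},\qquad s_0\leq s\leq s_1.
\end{align}
Here $\varepsilon_1>0$ is a sufficiently small constant. Neither $\varepsilon_1$ nor any other constant depends on $s_1$ or $E_0$.

We start with pointwise bounds on the nonlinearity. Let $h=\cC''(x,\cD v)$, which is a symmetric bilinear form. Its derivative $\partial_sh$ is taken componentwise in a frame $(\partial_s,s^{-1}\mathbf e_1,\dots,s^{-1}\mathbf e_n)$ with $\mathbf e_a$ orthonormal on $\HH^n$. Such a frame is parallel along the rays $\omega=\text{const}$.

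\begin{lemma}\label{l:nonlinear}
For $j\leq2m-1$ and $|\alpha|\leq2m$ we have
\begin{align}
|F|_j&\lesssim|\cD v|_m|\cD v|_{j+1},\label{e:F}\\
\big|\Gamma^\alpha F+\cD^*(h\,\cD\Gamma^\alpha v)\big|&\lesssim|\cD v|_m|\cD v|_{2m},\label{e:top}\\
|h|+|\partial_sh|&\lesssim|\cD v|_1,\label{e:h}\\
|\cD v|_{2m}&\lesssim\sum_{|\beta|\leq2m}|\cD\Gamma^\beta v|.\label{e:elliptic}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{e:frame} we have $|\cD^*g|_j\lesssim|g|_{j+1}$. Since $\cC$ is built from contractions with $\eta$, and $\Gamma\eta=0$, Lie derivatives obey the usual chain rule. Hence any derivative $\partial_x^i\Gamma^\beta$ of $\cC'(x,\cD v)$ is a linear combination of terms
\begin{align}\label{e:chain}
\big(\partial_x^{i'}\cC^{(1+r)}\big)(x,\cD v)\big[Z_1\cD v,\dots,Z_r\cD v\big],\qquad r\geq0.
\end{align}
Here the $Z_a$ are products of $\partial_x$ and the $\Gamma$, of total order at most $i+|\beta|$. The multilinear form in \eqref{e:chain} is $\cO(|\cD v|^{\max\{2-r,0\}})$, uniformly in $(t,x,y)$. If $i+|\beta|\leq2m+1$, then at most one $Z_a$ has order greater than $m$. So \eqref{e:chain} is bounded by $C|\cD v|_m|\cD v|_{l}$, where $l$ is the largest order that occurs. This proves \eqref{e:F}.

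In $\Gamma^\alpha(\cC'(x,\cD v))-h\,\cD\Gamma^\alpha v$ only terms with $l\leq2m-1$ remain. One further derivative leads to $l\leq2m$, which proves \eqref{e:top}. In the frame above, $\cC$ does not depend explicitly on $s$, so \eqref{e:h} follows from \eqref{e:frame}.

Finally, let $f=\Gamma^\beta v$. By \eqref{e:ids} and \eqref{e:v},
\begin{align*}
\partial_x\partial f=P_1\partial f+P_2\partial Tf,\qquad\partial_xTf=P_5Tf+P_6\big(\dv\partial f+\Gamma^\beta F\big).
\end{align*}
For $i\geq1$ and $i+|\beta|\leq2m$, we apply $\partial_x^{i-1}$ and use \eqref{e:frame} to find
\begin{align*}
|\partial_x^i\cD f|\lesssim\sum_{i'<i}\Big(|\partial_x^{i'}\cD f|+\sum_\Gamma|\partial_x^{i'}\cD\Gamma f|\Big)+|F|_{2m-1}.
\end{align*}
Induction on $i$ gives \eqref{e:elliptic} with the extra term $|F|_{2m-1}$ on the right. By \eqref{e:F} and \eqref{e:boot}, this term can be absorbed if $\varepsilon_1$ is small.
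\end{proof}

Our first energy estimate uses the multiplier $\partial_s+\frac n{2s}$. It controls all components of $\cD v$ with the same weight, and it does not lose derivatives.

\begin{lemma}\label{l:energy1}
For $s_0\leq s\leq s_1$ we have
\begin{align}\label{e:N}
\cN(s):=s^{n/2}\big\lVert|\cD v|_{2m}\big\rVert_{L^2(\Sigma_s,\mathrm d\omega\,\mathrm dx)}\lesssim E_0.
\end{align}
Consequently, for all $\omega\in\HH^n$,
\begin{align}\label{e:point1}
\big\lVert|\cD v|_{m+4}\big\rVert_{L^2_x}\lesssim E_0s^{-n/2}\varpi^{-(n-1)/2}.
\end{align}
\end{lemma}
\begin{proof}
In this proof, norms and scalar products are those of $L^2(\mathrm d\omega\dd x)$. Let $f=\Gamma^\alpha v$ with $|\alpha|\leq2m$. By \eqref{e:top}, \eqref{e:h}, \eqref{e:boot}, and $n\geq2$,
\begin{align}\label{e:lin}
\cL f+\cD^*(h\,\cD f)=\mathcal R,\qquad s^{n/2}\norm{\mathcal R}\lesssim\varepsilon_1s^{-1-\delta}\cN,\qquad|h|+|\partial_sh|\lesssim\varepsilon_1s^{-1-\delta}.
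\end{align}
Put $z=s^{n/2}f$ and
\begin{align*}
q=s^{n/2}\cD f=\Big(z_s-\frac n{2s}z,\ s^{-1}\nabla_\omega z,\ Tz\Big).
\end{align*}
By \eqref{e:gap} and Lemma~\ref{l:coercive}, we have $\norm{s^{-1}z}+\norm{z_s}\lesssim\norm q$ and
\begin{align*}
e_0:=\tfrac12\big(\norm{z_s}^2+s^{-2}\langle Bz,z\rangle+\langle Az,z\rangle\big)\approx\norm q^2.
\end{align*}

We multiply \eqref{e:lin} by $s^{-n/2}z_s$ and integrate against $s^n\dd\omega\dd x$. By \eqref{e:conj}, the first term gives $e_0'+s^{-3}\langle Bz,z\rangle\geq e_0'$. Let $(hq)_0$ be the component of $hq$ that is paired with the $s$-derivative. Integration by parts turns the second term into
\begin{align*}
-\frac{\mathrm d}{\mathrm ds}\langle(hq)_0,z_s\rangle+\big\langle hq,s^{n/2}\cD(s^{-n/2}z_s)\big\rangle.
\end{align*}
Moreover,
\begin{align*}
s^{n/2}\cD(s^{-n/2}z_s)=q_s+\Big(-\frac n{2s^2}z,\ s^{-2}\nabla_\omega z,\ 0\Big),
\end{align*}
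and the last term has norm at most $Cs^{-1}\norm q$. Since $h$ is symmetric, the corrected energy
\begin{align*}
e=e_0+\tfrac12\langle hq,q\rangle-\langle(hq)_0,z_s\rangle
\end{align*}
satisfies
\begin{align*}
e'\leq C\big(\norm h_{L^\infty}+\norm{\partial_sh}_{L^\infty}\big)\norm q^2+Cs^{n/2}\norm{\mathcal R}\norm q\leq C\varepsilon_1s^{-1-\delta}\cN^2.
\end{align*}
For small $\varepsilon_1$ we have $e\approx\norm q^2$. By \eqref{e:elliptic}, the sum of these energies over $|\alpha|\leq2m$ is comparable to $\cN^2$. Gr\"onwall's inequality and \eqref{e:initial} give \eqref{e:N}. Since $2m-n=m+4$, estimate \eqref{e:point1} follows from \eqref{e:sobolev}.
\end{proof}

To gain decay near the light cone we also use the multiplier $\partial_t$. Let $\mathcal A\geq0$ be a self-adjoint operator on a Hilbert space. Let $f(t,y)$ be a solution of $f_{tt}-\Delta_yf+\mathcal Af=g$ with values in its domain, supported in $|y|\leq t-1$. Define
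\begin{align*}
\mathsf E[f](s)^2=\int_{\RR^n}\Big(\norm{\varpi^{-1}f_t}^2+\sum_a\norm{t^{-1}L_af}^2+\norm{\mathcal A^{1/2}f}^2\Big)\Big|_{t=\sqrt{s^2+|y|^2}}\dd y.
\end{align*}
The divergence theorem gives $\frac{\mathrm d}{\mathrm ds}\mathsf E[f]^2=2\operatorname{Re}\int\langle g,\varpi^{-1}f_t\rangle\dd y$. This yields the usual hyperboloidal energy inequality
\begin{align}\label{e:hyp}
\mathsf E[f](s)\leq\mathsf E[f](s_0)+\int_{s_0}^s\Big(\int_{\RR^n}\norm g^2\big|_{t=\sqrt{\sigma^2+|y|^2}}\dd y\Big)^{1/2}\dd\sigma.
\end{align}

\begin{lemma}\label{l:energy2}
For $s_0\leq s\leq s_1$ and $|\alpha|+j\leq m+3$ we have
\begin{align}
\big\lVert|F|_{2m-1}\big\rVert_{L^2(\Sigma_s,\mathrm dy\,\mathrm dx)}&\lesssim E_0s^{-1-\delta},\label{e:FL2}\\
\norm{T\Gamma^\alpha v}_{H^j_x}&\lesssim E_0t^{-n/2}.\label{e:point2}
\end{align}
\end{lemma}
\begin{proof}
Since $\mathrm dy=s^n\varpi\dd\omega$, estimate \eqref{e:FL2} follows from \eqref{e:F}, \eqref{e:boot}, and \eqref{e:N}. For $|\beta|+j\leq2m-1$, apply \eqref{e:hyp} to $(1+A)^{j/2}\Gamma^\beta v$, with $\mathcal A=A$ on $L^2(\RR)$. By Lemma~\ref{l:coercive} we get $\int\norm{T\Gamma^\beta v}_{H^j_x}^2\dd y\lesssim E_0^2$ on each hyperboloid. Since $2m-1-n=m+3$, the first inequality in \eqref{e:sobolev} gives \eqref{e:point2}.
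\end{proof}

\section{Decay estimates}\label{s:decay}

The energy estimates fall short of \eqref{e:boot} by the factor $s^{-\delta}$. We recover this factor from Proposition~\ref{p:disp}, beginning with a statement in one space dimension.

\begin{lemma}\label{l:ray}
Let $0\leq j\leq m+1$ and $b>0$. Let $z,g_1,g_2$ be smooth on $[s_0,s_1]\times\RR$ and supported in $|x|\leq s$. Assume that $z_{ss}+Az=g_1+s^{-2}g_2$ and
\begin{align*}
\norm{Tz}_{H^{j+2}}+\norm{Tz_s}_{L^2}+s\norm{g_1}_{L^1}+\norm{Tg_2}_{L^2}\leq b,\qquad s\in[s_0,s_1].
\end{align*}
Then $\norm{Tz(s)}_{W^{j,\infty}}\lesssim b\,s^{-3\delta}$ for $s\in[s_0,s_1]$.
\end{lemma}
\begin{proof}
Fix $s$, and set
\begin{align*}
s'=s^{\kappa/3},\qquad\nu=s^{-6\delta},\qquad P=\mathbf 1_{(\nu,\infty)}(\sqrt A).
\end{align*}
If $s'\leq s_0$, the claim follows from Sobolev embedding. We thus assume $s'>s_0$.

We first treat low frequencies. By (H2), the Bloch transform of $T(1-P)z$ is supported in $|\xi|\leq\nu/\sqrt\theta$. Using \eqref{e:bloch}, the Cauchy-Schwarz inequality in $\xi$, and Lemma~\ref{l:coercive}, we find
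\begin{align*}
\norm{T(1-P)z(s)}_{W^{j,\infty}}\lesssim\nu^{1/2}\norm{T(1-P)z(s)}_{H^{j+1}}\lesssim b\,s^{-3\delta}.
\end{align*}

For the remaining frequencies, let $\zeta=(1+A)^{-2}Pz(s)$. Duhamel's formula reads
\begin{align*}
\zeta=(1+A)^{-2}P\bigg[&\cos\big((s-s')\sqrt A\big)z(s')+\frac{\sin((s-s')\sqrt A)}{\sqrt A}z_s(s')\\
&+\int_{s'}^s\frac{\sin((s-\sigma)\sqrt A)}{\sqrt A}\big(g_1(\sigma)+\sigma^{-2}g_2(\sigma)\big)\dd\sigma\bigg].
\end{align*}
By \eqref{e:poincare} we have $\norm{z(s')}_{L^1}+\norm{z_s(s')}_{L^1}\lesssim b(s')^{3/2}$. The multipliers $\mathbf 1_{\mu>\nu}$ and $\mu^{-1}\mathbf 1_{\mu>\nu}$ have $BV$-norm at most $C\nu^{-1}$. So Proposition~\ref{p:disp} applies to the data and to $g_1$. For $g_2$ we use Sobolev embedding and $\norm{A^{-1/2}Pg_2}_{L^2}\leq\nu^{-2}\norm{A^{1/2}g_2}_{L^2}\lesssim\nu^{-2}b$. Altogether,
\begin{align*}
\norm\zeta_{L^\infty}\lesssim\frac b\nu\,\frac{(s')^{3/2}}{s^\kappa}+\frac b\nu\int_{s'}^s\frac{\mathrm d\sigma}{\sigma(1+s-\sigma)^\kappa}+\frac b{\nu^2s'}\lesssim b\,\nu^{-2}s^{-\kappa/3},
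\end{align*}
because the integral is $\cO(s^{-\kappa}\log s)$. On the other hand, Lemma~\ref{l:coercive} gives
\begin{align*}
\norm\zeta_{W^{j+6,\infty}}\lesssim\norm{Pz(s)}_{H^{j+3}}\lesssim\nu^{-1}\norm{Tz(s)}_{H^{j+2}}\leq b\,\nu^{-2}.
\end{align*}
Interpolating by the Landau-Kolmogorov inequality and recalling \eqref{e:constants}, we conclude that
\begin{align*}
\norm{TPz(s)}_{W^{j,\infty}}\lesssim\norm\zeta_{W^{j+5,\infty}}\lesssim b\,\nu^{-2}s^{-\frac\kappa{3(j+6)}}\leq b\,s^{12\delta-15\delta}.
\end{align*}
Adding the two frequency ranges proves the lemma.
\end{proof}

\begin{proposition}\label{p:improve}
For $s_0\leq s\leq s_1$ we have
\begin{align}\label{e:improved}
|Tv|_{m+1}\lesssim E_0t^{-n/2}s^{-3\delta},\qquad\varpi^{1/2}|\cD v|_m\lesssim E_0s^{-n/2-\delta},\qquad|v|+|v_x|\lesssim E_0.
\end{align}
\end{proposition}
\begin{proof}
Fix $\omega\in\HH^n$ and $|\alpha|+j\leq m+1$. Let $z=s^{n/2}\Gamma^\alpha v$. By \eqref{e:conj}, its restriction to the ray through $\omega$ solves the equation of Lemma~\ref{l:ray} with $g_1=s^{n/2}\Gamma^\alpha F$ and $g_2=-Bz$. The support condition holds by \eqref{e:support}. Since $B$ is a polynomial of degree two in the $\Gamma$, estimates \eqref{e:point2} and \eqref{e:frame} give
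\begin{align*}
\norm{Tz}_{H^{j+2}_x}+\norm{Tz_s}_{L^2_x}+\norm{Tg_2}_{L^2_x}\lesssim E_0\varpi^{-n/2}.
\end{align*}
By \eqref{e:F}, \eqref{e:point1}, and $n\geq2$,
\begin{align*}
\norm{g_1}_{L^1_x}\lesssim s^{n/2}\big\lVert|\cD v|_{m+2}\big\rVert_{L^2_x}^2\lesssim E_0^2s^{-n/2}\varpi^{1-n}\leq E_0s^{-1}\varpi^{-n/2}.
\end{align*}
Lemma~\ref{l:ray} with $b=CE_0\varpi^{-n/2}$ yields the first bound in \eqref{e:improved}.

Next let $|\alpha|+j\leq m$. For fixed $(t,y)$, let $g(x)$ be a component of $\partial\Gamma^\alpha v$ in an orthonormal frame. By \eqref{e:point1}, \eqref{e:frame}, and the bound just proved,
\begin{align*}
\norm g_{L^2}+s^{3\delta}\norm{Tg}_{W^{j,\infty}}\lesssim E_0s^{-n/2}\varpi^{-1/2}.
\end{align*}
Estimate \eqref{e:interp} with $r=s^{2\delta}$ gives $\norm g_{L^\infty}\lesssim E_0s^{-n/2-\delta}\varpi^{-1/2}$. The first identity in \eqref{e:ids} extends this bound to $\norm g_{W^{j,\infty}}$, which proves the second estimate in \eqref{e:improved}.

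Finally, \eqref{e:poincare} and \eqref{e:point2} give $|v|\lesssim E_0s^{1/2}t^{-n/2}\leq E_0$, and $|v_x|\lesssim|v|+|Tv|$ by \eqref{e:ids}.
\end{proof}

\section{Proof of the main result}\label{s:proof}

We close the nonlinear argument with Proposition~\ref{p:improve}, and then bound the phase and construct the scattering state.

\begin{proof}[Proof of Theorem~\ref{t:main}]
We keep the shifted time variable of \S\ref{s:local} and set $\gamma=\delta/2$.

\emph{Global existence.} Let $s_*$ be the supremum of all $s_1>s_0$ such that the smooth solution exists up to $\Sigma_{s_1}$ and satisfies \eqref{e:tube} and \eqref{e:boot}. For small $E_0$ we have $s_*>s_0$ by \eqref{e:initial}. Proposition~\ref{p:improve} and \eqref{e:back} show that, for $s<s_*$, both bounds hold with $CE_0$ in place of $r_0$ and $\varepsilon_1$. Choose $\varepsilon$ so small that $C\varepsilon\leq\frac12\min\{r_0,\varepsilon_1\}$.

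Suppose that $s_*$ is finite. Then $v$ and its first derivatives are bounded for $s<s_*$. By the formulas for $u_x$ and $\partial_\mu u$ in the proof of Proposition~\ref{p:equation}, the same is true of $u-\phi$. So the solution extends beyond $\Sigma_{s_*}$. By continuity and compact support, \eqref{e:tube} and \eqref{e:boot} persist for slightly larger $s$, which is a contradiction. Hence $s_*=\infty$, and the estimates of \S\ref{s:energy} and \S\ref{s:decay} hold for all $s\geq s_0$. Since $s\geq\sqrt t$ on $\cK$, the bound \eqref{e:main2} follows from \eqref{e:improved} and \eqref{e:initial}.

\emph{Decay of the phase.} We estimate each Bloch frequency separately. Let $|\alpha|\leq n+2$. We have $\sup_\xi\norm{\check g(\xi)}_{L^2(0,1)}\lesssim\norm g_{W^{1,1}(\RR)}$. Moreover, \eqref{e:F} and \eqref{e:point1} give
\begin{align*}
\norm{\Gamma^\alpha F}_{W^{1,1}_x}\lesssim\big\lVert|\cD v|_m\big\rVert_{L^2_x}^2\lesssim E_0s^{-n/2}\varpi^{-1/2}\big\lVert|\cD v|_m\big\rVert_{L^2_x}.
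\end{align*}
By \eqref{e:N}, the $L^2(\mathrm dy)$-norm of the right-hand side is at most $CE_0^2s^{-1}$. We apply \eqref{e:hyp} with $\mathcal A=A_\xi$ and obtain
\begin{align*}
\mathsf E[\Gamma^\alpha\check v(\xi)](s)\lesssim E_0\log s,\qquad\text{uniformly in }\xi\in[-\pi,\pi].
\end{align*}
Now let $f=\Gamma^\alpha v$ with $|\alpha|\leq2$. By (H2) and \eqref{e:sobolev},
\begin{align*}
\norm{\check f(\xi)}_{L^\infty(0,1)}\lesssim\norm{\check f(\xi)}_{H^1(0,1)}\lesssim|\xi|^{-1}\norm{A_\xi^{1/2}\check f(\xi)}_{L^2(0,1)}\lesssim|\xi|^{-1}E_0t^{-n/2}\log s.
\end{align*}
By \eqref{e:support}, \eqref{e:poincare}, and \eqref{e:point2} we also have $\norm{\check f(\xi)}_{L^\infty}\lesssim s\norm f_{L^\infty_x}\lesssim s^{3/2}E_0t^{-n/2}$. In \eqref{e:bloch} we use the first bound for $|\xi|\geq s^{-2}$ and the second for $|\xi|\leq s^{-2}$. This gives $|f|\lesssim E_0t^{-n/2}\log^2s$. Derivatives in $x$ are controlled by \eqref{e:ids} and \eqref{e:improved}. Together with \eqref{e:initial}, we arrive at
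\begin{align}\label{e:v2}
[v]_2\lesssim E_0t^{-n/2}\log^2t,\qquad t\geq s_0.
\end{align}
This bounds $\psi$, and \eqref{e:main1} follows from \eqref{e:back}.

\emph{Scattering.} For $\tau\geq s_0^2$, let $v^\tau$ be the solution of $\cL v^\tau=0$ with the same Cauchy data as $v$ at $t=\tau$. The function $f=(v-v^\tau)\mathbf 1_{t\geq\tau}$ is $C^1$ and piecewise smooth. It solves $\cL f=F\mathbf 1_{t\geq\tau}$ and is supported in $\cK\cap\{s\geq\sqrt\tau\}$. By \eqref{e:hyp} and \eqref{e:FL2}, we have $\mathsf E[f](s)\lesssim E_0\tau^{-\gamma}$ for all $s$. The energy identity on the slices $t=\text{const}$ then gives, for $t\geq\tau$,
\begin{align*}
\norm{(f,f_t)(t)}_X^2=2\int_\tau^t\!\int_{\RR^d}F\cdot f_t\leq2\int_{\sqrt\tau}^\infty\norm F_{L^2(\Sigma_s,\mathrm dy\,\mathrm dx)}\,\mathsf E[f](s)\dd s\lesssim E_0^2\tau^{-2\gamma}.
\end{align*}
The linear flow preserves the norm of $X$. So the solutions $v^\tau$ form a Cauchy family as $\tau\to\infty$, and their limit $u_+$ satisfies
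\begin{align*}
\norm{(v,v_t)(t)-(u_+,\partial_tu_+)(t)}_X\lesssim E_0t^{-\gamma}
\end{align*}
for $t\geq s_0^2$. By \eqref{e:initial}, this estimate extends to $t\geq s_0$.

It remains to replace $v$ by $u-\phi$. At time $t$ their difference is supported in a ball of volume $\cO(t^{n+1})$. By \eqref{e:back} and \eqref{e:v2}, its Cauchy data have $X$-norm at most
\begin{align*}
CE_0^2\,t^{\frac{n+1}2-n}\log^4t\lesssim E_0t^{-\gamma},
\end{align*}
where we used $n\geq2$ and $\gamma<\frac12$. This proves \eqref{e:main3}.
\end{proof}

\section{Spectral stability analysis}\label{s:spec}

We finish by checking (H1)--(H3) for the waves in Corollary~\ref{c:examples}.

\begin{proof}[Proof of Corollary~\ref{c:examples}]
(i) If $\phi'$ had a zero, then $\phi$ would be even about it by ODE uniqueness. This is incompatible with $\phi(\cdot+1)=\phi+\ell$ and $\ell\neq0$. So $\phi'$ has no zeros. Since $\phi$ maps onto $\RR$ and $V$ is nonconstant, we have $\phi''\not\equiv0$. The classical ground state substitution gives
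\begin{align*}
\langle A_\xi f,f\rangle=\int_0^1|\phi'|^2|g'|^2\dd x,\qquad g=f/\phi'.
\end{align*}
As $g(1)=\re^{\ri\xi}g(0)$, we have $\norm{g'}_{L^2}\geq|\xi|\norm g_{L^2}$ for $|\xi|\leq\pi$. This proves (H2). The form vanishes only for constant $g$, which proves (H3).

(ii) The wave has speed $c=-\omega/k\in(-1,1)$. In its rest frame the profile is $\phi=a\re^{\ri k_0x}$ with $k_0^2=-f(a^2)$. Rescaling multiplies $f$ by a positive constant, so we may assume $|k_0|=2\pi$. Put $b=a^2f'(a^2)$. In the periodic orthonormal frame $(\phi/a,\ri\phi/a)$ of $\mathbb C\simeq\RR^2$, the operator $A_\xi$ has the symbol
\begin{align*}
\begin{pmatrix}\zeta^2+2b&2\ri k_0\zeta\\-2\ri k_0\zeta&\zeta^2\end{pmatrix},\qquad\zeta\in\xi+2\pi\ZZ;
\end{align*}
compare \cite[\S7]{BGR}. By assumption $b>2k_0^2$, so the trace is positive and the determinant is nonnegative. The smaller eigenvalue is at least their quotient,
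\begin{align*}
\zeta^2\,\frac{\zeta^2+2b-4k_0^2}{2\zeta^2+2b}\gtrsim\zeta^2.
\end{align*}
This proves (H2). For $\zeta=0$ the kernel is spanned by $(0,1)^\top$, which corresponds to $\phi'$. So (H3) holds.

(iii) By (H3) and the implicit function theorem, for small $\epsilon$ there are a small $\beta\in\RR$ and a small periodic $g\perp\phi'$, depending smoothly on $\epsilon$, such that $\phi_\epsilon=\phi+g$ solves
\begin{align*}
-\phi_\epsilon''+(V+\epsilon V_1)'(\phi_\epsilon)=\beta\phi'.
\end{align*}
Integrating against $\phi_\epsilon'$ over one period gives $\beta=0$. Thus $\phi_\epsilon$ satisfies (H1). For $(\xi,\epsilon)$ near $(0,0)$, the associated Bloch operator has a simple lowest eigenvalue $\lambda(\xi,\epsilon)$, and the rest of its spectrum is bounded below by a positive constant. This eigenvalue is smooth and even in $\xi$. It vanishes at $\xi=0$ because $\phi_\epsilon'$ lies in the kernel, and $\partial_\xi^2\lambda\geq\theta$ by continuity. This gives (H3), as well as (H2) for small $|\xi|$. For the remaining $\xi$, (H2) follows by continuity in $\epsilon$.
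\end{proof}

\begin{remark}
Let $N=1$ and assume (H1). If $\ell=0$, then $\phi'$ has a zero, so $A$ has negative spectrum by Lemma~\ref{l:basic}. If $\ell\neq0$, then Corollary~\ref{c:examples}(i) applies. Hence, in dimensions $d\geq3$, every scalar wave satisfying (H1) is either spectrally unstable or nonlinearly asymptotically stable.
\end{remark}

\end{document}
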